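\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[Torsion locus at CM points]{The torsion locus of a normal function at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 14C25, 11G18}

\begin{abstract}
We prove Klingler's Andr\'e--Oort conjecture for the normal functions of algebraic cycles on powers of a Hodge generic abelian scheme over $\Qbar$. We also show that only finitely many plane quartics with simple CM Jacobian have a Ceresa cycle with torsion Abel--Jacobi invariant.
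\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible variety over $\Qbar\subset\C$, and let $X\to S$ be a principally polarized abelian scheme of relative dimension $d$. Fix $p$ with $1\le p\le d$, and consider the variations of Hodge structure of weight $-1$
$$
V=H_1(X/S,\Z),\qquad H=H^{2p-1}(X/S,\Z(p)).
$$
By a \emph{cycle} we mean a class $Z\in CH^p(X)$ which is homologically trivial on the fibers. Its Abel--Jacobi invariants form an admissible normal function $\nu_Z$, that is, an admissible extension $E$ of $\Z(0)$ by $H$. A point $s\in S(\C)$ is \emph{special} if the Mumford--Tate group of $V_s\oplus E_s$ is a torus. This means that $X_s$ has complex multiplication and $\nu_Z(s)$ is torsion. We say that $\nu_Z$ is \emph{of Shimura type} if the generic Mumford--Tate datum of $V\oplus E$ is a mixed Shimura datum and $S$ dominates the associated connected mixed Shimura variety.

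Brosnan and Pearlstein \cite{BP1,BP2} proved that every multiple of $\nu_Z$ has an algebraic zero locus. The union of these loci is the torsion locus of $\nu_Z$. It should be governed by Klingler's Zilber--Pink conjecture for variations of mixed Hodge structure, whose Andr\'e--Oort case \cite[Conjecture 5.2]{Kl} reads as follows in our setting.

\begin{conjecture}\label{conj}
If the special points are Zariski dense in $S$, then $\nu_Z$ is of Shimura type.
\end{conjecture}

Let $L$ be the generic Hodge group of $V$. Call $X$ \emph{of symplectic type} if $L_\C\cong\Sp_{2r}$ and $V_\C$ is a sum of copies of the standard representation. Examples are all powers of a Hodge generic abelian scheme, and in particular of a non-isotrivial elliptic scheme. We prove Conjecture \ref{conj} for all cycles on all such $X$ (Theorem \ref{thm:AO}). When the moduli map $S\to\cA_d$ is quasi-finite we prove more: linearly independent normal functions of cycles have independent values at \emph{every} CM point of a dense Zariski open set (Theorem \ref{thm:spec}). The method also applies to other groups $L$. It shows that only finitely many smooth plane quartics with simple CM Jacobian have a Ceresa cycle with torsion Abel--Jacobi invariant (Theorem \ref{thm:quartic}).

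For sections of abelian schemes, Conjecture \ref{conj} is a theorem of Gao and Tsimerman \cite{Gao,Ts}. For non-algebraic intermediate Jacobians, much is known about the positive dimensional components of the torsion locus \cite{BU,GZ,KT}, and Hodge generic algebraic points are known to be dense \cite{BBU}. The difficulty lies with the isolated points. The Bloch--Beilinson conjectures predict that a Galois conjugate of a zero of $\nu_Z$ is again a zero, but this is open (see \cite{Ch}). One therefore has no Galois orbit to count.

Here is the plan of the proof. A CM fiber $X_s$ carries many divisors. Intersecting $Z_s$ with $d-p$ of them and summing the resulting zero-cycle, we obtain a point of $X_s$, called a \emph{shadow} of $Z_s$. We replace the condition that $\nu_Z(s)$ be torsion by its consequence:
\begin{itemize}
\item[(*)] Every shadow of $Z_s$ is a torsion point.
\end{itemize}
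This condition is Galois invariant. Although it concerns only a small quotient of the intermediate Jacobian, we show in \S2 that it imposes a nontrivial equation of small height on the real grading of $E_s$. In \S3 we show that such equations cannot vary algebraically through a Hodge generic point. In \S4 we conclude by the counting method of Pila and Zannier \cite{PZ}.

Shadows are the Chow--Heegner points of \cite{DRS}. They are used to detect Ceresa cycles in \cite{EM} and in \cite{ELS}, from which we take the name. The closest earlier work is \cite{BDDS}, where shadows defined over a whole family are combined with the relative Manin--Mumford theorem. In our situation the generic fiber may have only torsion shadows. The divisors we use exist on individual CM fibers, so they have to be counted along with the points.

We do not prove the Galois invariance of the zero locus itself, and we obtain nothing about its isolated points away from CM fibers.

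\section{The torsion locus at a CM point}

In this section and the next we assume:
\begin{enumerate}
\item[(a)] $\dim S>0$, and the moduli map $S\to\cA_d$ is quasi-finite;
\item[(b)] the adjoint group of $L$ is $\Q$-simple;
\item[(c)] the weights of a maximal torus of $L_\C$ on $V_\C$ are $\pm e_1,\dots,\pm e_r$, with any multiplicities, where $e_1,\dots,e_r$ are linearly independent.
\end{enumerate}
Conditions (b) and (c) hold if $X$ is of symplectic type. All our conclusions are insensitive to replacing $S$ by a dense open subset or a connected finite \'etale cover, and we do this freely.

\subsection*{Gradings}
Fix cycles $Z_1,\dots,Z_m$, and let $E$ now denote the extension of $\Z(0)$ by $H^m=H^{\oplus m}$ which they define. Trivialize the local systems on the universal cover of $S$, and choose an integral lift $e\in E$ of $1$. Since $E$ has weights $0$ and $-1$, exactly one real grading of its weight filtration preserves the Hodge filtration \cite[\S2]{BP1}. Equivalently, there is a unique $b(s)\in H^m_\R$ with
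\begin{equation}\label{eq:b}
e-b(s)\in F^0E_s.
\end{equation}
The function $b$ is real analytic and lifts $(\nu_{Z_1},\dots,\nu_{Z_m})$. For $a\in\Z^m$ we put $Z_a=\sum a_iZ_i$, and we regard $a$ as a map $H^m\to H$.

\subsection*{Monodromy}
Let $G$ and $M$ be the connected algebraic monodromy groups of $V\oplus E$ and of $V$. The kernel $U$ of $G\to M$ acts trivially on $H$. We identify it, by its action on $e$, with a subspace of $H^m_\Q$. The corresponding space for the single cycle $Z_a$ is $a(U)\subset H_\Q$.

\begin{lem}\label{lem:mon}
The space $U$ is stable under $L$, we have $M=L^{\mathrm{der}}$, and $b$ is constant modulo $U_\R$.
\end{lem}

\begin{proof}
The connected monodromy group of an admissible variation is normal in the derived group of its generic Mumford--Tate group \cite[Theorem 1]{An}. This gives the first assertion. It also gives the second, by (b), since $M\ne1$ by (a).

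For the third we may assume that the monodromy lies in $G$. Then it acts on $E_\Q/U$ through the semisimple group $M$, so the invariants of $E_\Q/U$ surject onto $\Q(0)$. These invariants form a constant sub-variation \cite[(4.19)]{SZ}. Its real grading provides a flat real lift of $1$ in $F^0$, which must be the image of $e-b$.
\end{proof}

We call $Z_a$ \emph{visible} if one of the characters $\pm e_i$ is a weight of $a(U)_\C$. The vectors $a$ for which $Z_a$ is not visible are those which kill the $\pm e_i$ weight spaces of $U_\C$. They form a saturated subgroup of $\Z^m$.

\subsection*{Shadows}
Put $n=d-p$. For $s\in S(\Qbar)$ and an $n$-tuple $D=(D_1,\dots,D_n)$ of divisors on $X_s$, the zero-cycle $Z_s\cdot D_1\cdots D_n$ has degree zero. Its sum in the group $X_s$ is the shadow $P(Z_s,D)$. Cup product with the classes of the $D_j$ is a morphism of Hodge structures
$$
\pi_D\colon H_s\to H^{2d-1}(X_s,\Z(d))=V_s .
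$$
Since Abel--Jacobi maps are compatible with intersection products,
\begin{equation}\label{eq:shadow}
P(Z_s,D)=\pi_D(\nu_Z(s)).
\end{equation}
Thus the shadow is multilinear in the classes $D_j\in\NS(X_s)$, and $(*)$ holds whenever $\nu_Z(s)$ is torsion.

\begin{lem}\label{lem:visible}
Let $Z_a$ be visible and let $s$ be a CM point. Then $\pi_D(a(U))\neq0$ for some $D$. The classes $D_j$ may be taken from any given spanning set of $\NS(X_s)_\Q$.
\end{lem}

\begin{proof}
The Hodge group of $X_s$ is a torus, so it lies in a maximal torus $T$ of $L$ defined over $\Q$. The space $H^2(X_s,\Q)^T$ consists of Hodge classes, and hence lies in $\NS(X_s)_\Q$.

Choose a nonzero $u\in a(U)_\C$ of weight $\epsilon=\pm e_i$, and a basis of $H^1(X_s,\C)$ consisting of weight vectors. By Poincar\'e duality there is a monomial $u'$ in this basis, of degree $2n+1$ and weight $-\epsilon$, with $u\wedge u'\ne0$. By (c), the factors of $u'$ consist of one vector of weight $-\epsilon$ and $n$ pairs of vectors of opposite weights. The product of each pair lies in $\NS(X_s)_\C$. Therefore $u\wedge D_1\wedge\dots\wedge D_n\neq0$ for some $D_j\in\NS(X_s)_\C$, and the lemma follows by multilinearity.
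\end{proof}

Let $k$ be a number field over which $S$, $X$ and the $Z_i$ are defined. By (a), CM points of $S$ are algebraic. Let $\Sigma$ be the set of CM points $s$ at which some visible $Z_a$ satisfies $(*)$. Shadows are defined algebraically, so $\Sigma$ is stable under $\mathrm{Gal}(\Qbar/k)$.

\subsection*{Heights}
The word definable refers to the o-minimal structure $\R_{\mathrm{an,exp}}$. Using products of discs and angular sectors in a normal crossing compactification, we cover $S(\C)$ by finitely many simply connected definable open sets $\Omega$. On each we fix a flat symplectic basis of $V$, the induced basis of $H$, and a lift $e$. Write $\tau(s)$ for the period matrix. By \cite[Theorem 1.5]{BKT} and \cite[\S5]{BBKT}, we may arrange that on each $\Omega$:
\begin{itemize}
\item the functions $\tau$ and $b$ are definable;
\item $\tau$ takes values in finitely many translates of Siegel's fundamental domain;
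\item $b$ is bounded (this is due to Brosnan and Pearlstein \cite{BP2}).
\end{itemize}
We also assume that a symmetric line bundle $\cL$, whose class is a multiple of the polarization, embeds $X$ in $\mathbb P^N_S$, and that each $Z_i$ is a combination of subschemes flat over $S$. Let $h$ denote logarithmic Weil heights and $\hat h$ the N\'eron--Tate height of $\cL$.

Fix $s\in\Sigma\cap\Omega$ and put $\delta=[k(s):k]$. Call a quantity \emph{small} if it is at most $c\delta^c$, where $c$, here and below, denotes a constant independent of $s$. We use two known estimates.
\begin{enumerate}
\item[(i)] The entries of $\tau(s)$ are algebraic, of bounded degree and small multiplicative height. The Faltings height of $X_s$ is small, and hence, after shrinking $S$, so is $h(s)$. Indeed, these heights are polynomially bounded in the discriminant of the CM point, which in turn is small. See \cite[Theorem 3.1]{PT}, \cite{Ts} and \cite{BSY}.
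\item[(ii)] Consider a principally polarized abelian variety of fixed dimension over a number field $K$. The number $\omega$ of its $K$-rational torsion points, and the inverse of the least positive N\'eron--Tate height $\eta$ of a $K$-point, are bounded polynomially in $[K:\Q]$ and the Faltings height \cite{GR}.
\end{enumerate}

The space $\NS(X_s)_\Q$ consists of the rational alternating forms on $V$ which vanish on $F^0V_s$. Apply Cramer's rule to these linear equations together with their conjugates. By (i) we obtain a basis of $\NS(X_s)_\Q$ consisting of integral forms with small entries. These correspond to Rosati symmetric endomorphisms $\alpha$, and $4\alpha=(1+\alpha)^2-(1-\alpha)^2$. Hence $\NS(X_s)_\Q$ is spanned by a set $\mathcal D$ of boundedly many classes $\phi^*\cL$, where each $\phi$ is an endomorphism whose matrix on $V$ has small entries. In particular the Rosati norm of $\phi$ is small.

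\begin{lem}\label{lem:height}
For $D\in\mathcal D^n$, the height $\hat h(P(Z_{i,s},D))$ is small.
\end{lem}

\begin{proof}
Write $D_j=\phi_j^*\cL$, and let $Y$ be a component of $Z_{i,s}$. It has bounded degree and height at most $c(1+h(s))$. Zhang's inequalities \cite[Theorem 5.2]{Zh} compare the essential minimum of a projective variety with the ratio of its height to its degree, up to constants depending on the dimensions. So $Y$ has a dense set of points of small height. On $X_s$ we have $|h-\hat h|\le c(1+h(s))$ by \cite{Si}, and $\phi_j$ multiplies $\hat h$ by at most a small factor. Therefore the image $Y'$ of $Y$ under
$$
(1,\phi_1,\dots,\phi_n)\colon X_s\to(\mathbb P^N)^{n+1}
$$
has small degree and small essential minimum in the Segre embedding. By Zhang's inequalities again, $Y'$ has small height.

Cut $Y'$ successively by one hyperplane from each of the last $n$ factors. At each stage the number of components is small, so a hyperplane with small integer coefficients meets them properly. By the arithmetic B\'ezout theorem \cite{BGS}, the resulting effective zero-cycle has small degree and height. Its first projection represents $Y\cdot D_1\cdots D_n$, and the sum of the points of this projection has small N\'eron--Tate height.
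\end{proof}

Let $P_i$ be the tuple of shadows $P(Z_{i,s},D)$ for $D\in\mathcal D^n$. It is a point of a bounded power of $X_s$. The Galois group of $k(s)$ acts on the lattice $\NS(X_s)$ through a finite group of bounded order, so the $P_i$ are defined over a field of degree at most $c\delta$. Since $s\in\Sigma$, the lattice
$$
\{a\in\Z^m:\textstyle\sum a_iP_i=0\}
$$
contains a vector $a$ with $Z_a$ visible. By Masser's theorem \cite[Theorem A]{Ma}, this lattice is generated by vectors of norm at most $m^{m-1}\omega(q/\eta)^{(m-1)/2}$, where $q\ge\eta$ bounds the heights of the $P_i$. This number is small by (i), (ii) and Lemma \ref{lem:height}. At least one generator $a$ gives a visible cycle.

For this $a$, choose $D\in\mathcal D^n$ as in Lemma \ref{lem:visible} and put $\pi=\pi_D\circ a$. By \eqref{eq:shadow}, the vector $\pi b(s)$ is integral, and its entries are small because $b$ is bounded. This proves the following statement.

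\begin{thm}\label{thm:arith}
For every $s\in\Sigma\cap\Omega$ there is a morphism of integral Hodge structures $\pi\colon H^m_s\to V_s$ with $\pi(U)\ne0$ such that the real coordinates of $(\tau(s),\pi,\pi b(s))$ are algebraic numbers of degree at most $c$ and multiplicative height at most $c[k(s):k]^c$.
\end{thm}

\section{Algebraic arcs}

The triples furnished by Theorem \ref{thm:arith} lie in the definable set $\Xi$ of all triples $(\tau(s),\pi,\pi b(s))$ with
\begin{equation}\label{eq:Xi}
s\in\Omega,\quad \pi\in\Hom(H^m_\R,V_\R),\quad \pi(U)\ne0,\quad \pi(F^0H^m_s)\subset F^0V_s.
\end{equation}
In this section we show that semialgebraic curves in $\Xi$ lie over the Hodge locus of $V$. An \emph{algebraic arc} will be a real analytic family $(s_t,\pi_t)$ satisfying \eqref{eq:Xi}, with $t$ in an open interval, such that
$$
t\mapsto(\tau_t,\pi_t,v_t)=(\tau(s_t),\pi_t,\pi_tb(s_t))
$$
is semialgebraic and $\tau_t$ is not constant.

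We use the following case of the Ax--Schanuel theorem of Gao--Klingler \cite[Theorem 1.1]{GK} and Chiu \cite{Chiu}. Consider an admissible graded-polarized integral variation on a smooth variety $Y$, with connected monodromy group $N$. Its period map $\Phi$ on the universal cover takes values in one $N(\C)$-orbit $\check D$. If $t\mapsto y_t$ is a nonconstant holomorphic germ with Zariski dense image in $Y$, then
\begin{equation}\label{eq:AS}
\dim\overline{\{(y_t,\Phi(y_t))\}}^{\,\mathrm{Zar}}\ \ge\ \dim\check D+1.
\end{equation}
Let $\check D_V$ and $\check D_E$ be the orbits attached to $V$ and to $V\oplus E$ on $S$. By (a),
\begin{equation}\label{eq:dimS}
\dim S\le\dim\check D_V.
\end{equation}

Suppose that an algebraic arc passes through a point $s_{t_0}$ which is Hodge generic for $V$. Extend $s_t$, $\tau_t$, $\pi_t$ and $v_t$ holomorphically to a disc about $t_0$. Then $(\tau_t,\pi_t,v_t)$ lies on a complex algebraic curve $\mathcal C$.

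Let $Y\subset S$ be the Zariski closure of the germ $s_t$. The generic Hodge group on $Y$ is $L$, and the variation $V$ is not isotrivial on $Y$. As in Lemma \ref{lem:mon}, its connected monodromy group on the smooth locus of $Y$ is therefore $M$. Since $\tau_t$ lies on an algebraic curve, \eqref{eq:AS} applied to $V$ gives $\dim Y\ge\dim\check D_V$. By \eqref{eq:dimS}, $Y=S$.

For $x\in\check D_E$, consider the affine subspace
$$
A_x=\{w\in H^m_\C: e-w\in F^0_xE\}.
$$
Let $x_t\in\check D_E$ be the period of $s_t$. For real $t$ we have $A_{x_t}=b(s_t)+F^0H^m_{s_t}$ by \eqref{eq:b}. Also $F^0V$ contains no nonzero real vector. Hence $(x,\tau,\pi,v)=(x_t,\tau_t,\pi_t,v_t)$ satisfies
\begin{equation}\label{eq:rel}
\pi(A_x)\subset v+F^0_\tau V,\qquad \pi(U_\C)\not\subset F^0_\tau V.
\end{equation}
The first condition is holomorphic and the second is open, so both persist for complex $t$ near $t_0$.

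Let $R\subset\check D_E$ be the constructible set of points $x$ which lie over $\tau$ and satisfy \eqref{eq:rel} for some $(\tau,\pi,v)\in\mathcal C$. The fibers of $\check D_E\to\check D_V$ have pure dimension $\dim\check D_E-\dim\check D_V$. The connected group $U_\C$ preserves each of their components, and it translates $A_x$. For fixed $(\tau,\pi,v)$, the set defined by \eqref{eq:rel} is closed in the fiber and contains no $U_\C$-orbit, so it has smaller dimension than the fiber. As $\mathcal C$ is a curve,
$$
\dim R\le\dim\check D_E-\dim\check D_V.
$$
By \eqref{eq:dimS}, the germ $(s_t,x_t)$ thus lies in a constructible set $S\times R$ of dimension at most $\dim\check D_E$. Since $Y=S$, this contradicts \eqref{eq:AS} for $V\oplus E$. We conclude:

\begin{thm}\label{thm:arc}
No point $s_t$ of an algebraic arc is Hodge generic for $V$.
\end{thm}

\section{Special points}

We keep assumptions (a)--(c) for the moment. A \emph{block} is a connected definable set which is open in a semialgebraic submanifold of a Euclidean space. We use the Pila--Wilkie theorem in the form \cite[Theorem 3.6]{Pi}. Given $\varepsilon>0$ and a bound on the degree, it provides finitely many definable families of blocks contained in $\Xi$, such that the algebraic points of $\Xi$ of that degree and of multiplicative height at most $T$ lie in $O(T^\varepsilon)$ of these blocks. We take $\varepsilon=1/(2c)$, with $c$ as in Theorem \ref{thm:arith}.

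Let $B_\Omega$ be the set of $s\in\Omega$ such that some block of these families contains both a point with first coordinate $\tau(s)$ and a point with a different first coordinate. This set is definable.

\begin{lem}\label{lem:B}
The set $B_\Omega$ is not Zariski dense in $S$.
\end{lem}

\begin{proof}
Let $s\in B_\Omega$. Two points of a block can be joined in it by a continuous semialgebraic path. So there is such a path $(\tau_t,\pi_t,v_t)$ in $\Xi$ with $\tau_0=\tau(s)$ and $\tau_t\neq\tau_0$ for $t>0$. By definable choice and analytic cell decomposition, its restriction to some interval $(0,t_1)$ comes from an algebraic arc.

By Theorem \ref{thm:arc}, each $\tau_t$ with $0<t<t_1$ has a rational Hodge tensor which is not fixed by $L$. One tensor serves for uncountably many $t$. It then serves for all $t\in(0,t_1)$ by analyticity, and for $t=0$ by continuity. Hence $B_\Omega$ lies in the Hodge locus of $V$, which is a countable union of proper algebraic subvarieties \cite{CDK}.

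Being definable, $B_\Omega$ is a finite union of connected real analytic manifolds. By Baire's theorem and analytic continuation, each of them lies in one of these subvarieties.
\end{proof}

Take the Zariski closure of the set of algebraic points of $\bigcup_\Omega B_\Omega$, and let $B$ be the union of its finitely many conjugates over $k$. Then $B$ is a proper closed subset of $S$.

Let $s\in\Sigma-B$ have degree $\delta$ over $k$. All its conjugates lie in $\Sigma-B$, and a fixed positive proportion of them lie in a single $\Omega$. By (a), they give at least $c'\delta$ distinct values of $\tau$, where $c'>0$ is independent of $s$. Theorem \ref{thm:arith} places over each of these values a point of $\Xi$ of bounded degree and of height at most $c\delta^c$. By the definition of $B_\Omega$, no two of these points lie in the same block. Therefore $\delta=O(\delta^{1/2})$, and $\delta$ is bounded. By (i), the set $\Sigma-B$ is finite. This gives the basic result of the paper.

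\begin{thm}\label{thm:shadow}
Assume {\rm(a)--(c)}, and let $\Lambda$ be a finitely generated group of cycles. There is a dense Zariski open set $S^\circ\subset S$ such that, for every CM point $s\in S^\circ$ and every visible $Z\in\Lambda$, some shadow of $Z_s$ has infinite order. In particular, $\nu_Z(s)$ has infinite order.
\end{thm}

Suppose that $X$ is of symplectic type and satisfies (a). The element $-1\in L$ acts on $H$ by $-1$. Hence the highest weight $\sum\lambda_ie_i$ of any constituent of $H_\C$ has $\sum\lambda_i$ odd. Its difference with the dominant weight $e_1$ is then a sum of positive roots, so $e_1$ is a weight of that constituent. Thus $Z_a$ is visible unless $a(U)=0$.

If $a(U)=0$, then $a(b)$ is constant by Lemma \ref{lem:mon}, and so is fixed by the affine monodromy action on $H_\R$. Since $M=L$ has no invariants in $H$, this fixed point is unique and therefore rational. So $\nu_{Z_a}$ is torsion. Theorem \ref{thm:shadow} now yields:

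\begin{thm}\label{thm:spec}
Let $X$ be of symplectic type and satisfy {\rm(a)}. If $\nu_{Z_1},\dots,\nu_{Z_m}$ are linearly independent over $\Z$, then so are their values at all CM points outside a proper Zariski closed subset of $S$.
\end{thm}

We turn to Conjecture \ref{conj}. Let $X$ be of symplectic type, drop assumption (a), and let $Z$ be a cycle whose special points are Zariski dense. Write
$$
H_\Q=H^{\mathrm{st}}\oplus H',
$$
where $H^{\mathrm{st}}$ is the isotypic part of the standard representation of $L$. A constituent of highest weight $\sum\lambda_ie_i$ has Hodge level $\sum\lambda_i$. Hence $H'$ has no nonzero $L$-stable subspace of level one.

By the first fundamental theorem for the symplectic group, the $L$-invariant cohomology classes on $X\times_SX$ are polynomials in invariant classes of degree two. After covering and shrinking $S$, the latter are rational combinations of classes of line bundles defined over $\Qbar$. So a positive multiple of the projector onto $H'$ is induced by a relative correspondence. Applying it to $Z$, we get a cycle $Z'$ whose normal function $\nu'$ is a multiple of the $H'$-component of $\nu_Z$. We claim that $\nu'$ is torsion.

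After adding a level structure and shrinking, the moduli map factors through a smooth surjection $S\to S_1$ with connected fibers, where $S_1$ is quasi-finite over $\cA_d$ and $X$ descends to $S_1$. We have $\dim S_1>0$, since $X$ has CM fibers while $L$ is not a torus.

Let $Y$ be the fiber over a Hodge generic point of $S_1$. On $Y$ the variation $H'$ is constant. By Griffiths transversality, the real lift of $\nu'|_Y$ has derivative in $(H')^{-1,0}\oplus(H')^{0,-1}$, so its periods lie in this space too. Their span is $L$-stable by \cite[Theorem 1]{An}, and hence is zero. By the theorem of the fixed part, $\nu'$ is constant on $Y$. Such fibers are dense, so by continuity of the derivative $\nu'$ is constant on every fiber of $S\to S_1$.

Choose a smooth irreducible locally closed $S_2\subset S$, defined over $\Qbar$, which is dominant and quasi-finite over $S_1$. The points of $S_2$ which lie in the same fiber as a special point are Zariski dense in $S_2$. They are CM points at which $\nu'$ is torsion. By Theorem \ref{thm:spec}, $\nu'|_{S_2}$ is torsion, and the claim follows.

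The variation $H^{\mathrm{st}}$ is a direct summand of $V_\Q^{\oplus l}$ for some $l$. A multiple of $\nu_Z$ may therefore be viewed as an admissible normal function with values in the abelian scheme $X^l$, that is, as an algebraic section $\sigma$ of $X^l$. The variation $V\oplus E$ generates the same tensor category as the variation attached to $(X^l,\sigma)$. Thus the map from $S$ to the universal abelian variety defined by $(X^l,\sigma)$ sends a dense set of points to special points. By the Andr\'e--Oort theorem for the universal abelian variety \cite{Gao,Ts}, the closure of its image is a special subvariety. This establishes the conjecture in the form announced.

\begin{thm}\label{thm:AO}
Let $X\to S$ be a principally polarized abelian scheme of symplectic type over $\Qbar$, and let $Z\in CH^p(X)$ be homologically trivial on the fibers. If the CM points at which $\nu_Z$ is torsion are Zariski dense in $S$, then $\nu_Z$ is of Shimura type.
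\end{thm}

\section{Plane quartics}

Embed a curve $C$ of genus $3$ in its Jacobian using a divisor class $\xi$ with $4\xi=K_C$, and let $Z=[C]-[-1]_*[C]$ be the Ceresa cycle. Up to torsion, its Abel--Jacobi invariant $\nu(C)$ is primitive, does not depend on $\xi$, and equals twice the harmonic volume of $C$ \cite{Har,Pu}. Let $b$ be its real lift to Teichm\"uller space. It is locally constant on the hyperelliptic locus.

\subsection*{The derivative at a hyperelliptic curve}
Fix a generator $\mathrm{vol}$ of $\bigwedge^3H^0(K_C)$. For a linear form $\ell$ on $H^0(K_C)$, write $\iota_\ell\mathrm{vol}=\alpha_1\wedge\alpha_2$, and define $\beta\in H^0(K_C)$ by $\ell(\alpha)=\int_C\alpha\wedge\bar\beta$. The class $\varphi_\ell=\alpha_1\wedge\alpha_2\wedge\bar\beta$ is primitive, and is quadratic in $\ell$. We write $\langle\ ,\ \rangle$ for the cup product pairing on $H$.

\begin{lem}\label{lem:conic}
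Let $C$ be hyperelliptic, and let $Q(\ell)=0$ be the equation of its canonical conic. Let $W\subset H_\Q$ be a subspace. Suppose that $b$ is constant modulo $W_\R$ along a holomorphic arc through $C$ which is not contained in the hyperelliptic locus. Then $Q(\ell)=\langle w,\varphi_\ell\rangle$ for some $w\in W_\C$.
\end{lem}

\begin{proof}
Let $u$ be a local equation of the hyperelliptic divisor, and put $w=\partial b/\partial u$ at $C$. Then $b-b(C)=uw+\bar u\bar w+o(|u|)$. As $u$ takes all arguments along the arc, $w\in W_\C$.

By Harris's variational formula \cite[\S5]{Har}, the $(1,0)$-derivative of $\langle b,\varphi_\ell\rangle$ is a fixed nonzero multiple of the quadratic differential
\begin{equation}\label{eq:harris}
\alpha_1\,\partial g_2-\alpha_2\,\partial g_1,\qquad\text{where }\ \partial\bar\partial g_i=\alpha_i\wedge\bar\beta .
\end{equation}
Write $C$ as $y^2=f(x)$ with $\deg f=8$, and identify $\alpha=p(x)\,dx/y$ with the polynomial $p$ of degree at most $2$. Put $\ell_j=\ell(x^j)$ and take $\mathrm{vol}=1\wedge x\wedge x^2$. The $g_i$ are functions of $x$ alone. By the Cauchy--Pompeiu formula, \eqref{eq:harris} is a fixed nonzero multiple of
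$$
\ell_z\!\left(\frac{p_1(x)p_2(z)-p_2(x)p_1(z)}{z-x}\right)\frac{dx^2}{y},
$$
where $\ell_z$ means $\ell$ applied in the variable $z$. The fraction in parentheses equals $\ell_2-\ell_1(x+z)+\ell_0xz$, on which $\ell_z$ takes the value $\ell_0\ell_2-\ell_1^2$. This is the equation of the canonical conic, and $dx^2/y$ is a nonzero multiple of $du$. Rescaling $w$ completes the proof.
\end{proof}

\subsection*{Reduction to three families}
Suppose that infinitely many non-hyperelliptic curves $C$ of genus $3$ have a simple CM Jacobian and torsion $\nu(C)$. Passing to a cover of an open subset of a component of their Zariski closure, we obtain a family of Jacobians $X\to S$ satisfying (a) in which these curves are dense. By \cite{Ts}, $S$ dominates a special subvariety of $\cA_3$. Let $\mathfrak D$ be its Hermitian symmetric domain.

The generic fiber of $X$ is simple and not of CM type. By \cite[(2.3)]{MZ}, the group $L$ is one of
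$$
\Sp_6,\qquad \mathrm{Res}_{F/\Q}\mathrm{SL}_2,\qquad \mathrm U(2,1),
$$
where $F$ is a totally real cubic field, and the unitary group is relative to an imaginary quadratic field. All three satisfy (b) and (c). By Theorem \ref{thm:shadow}, $Z$ is not visible. So $U$ lies in the sum $W$ of those constituents of $H$ which have no weight $\pm e_i$.

Let $\mathfrak D^\circ\subset\mathfrak D$ be the connected open set of non-hyperelliptic Jacobians. On it, $b$ is locally defined up to a sign and an additive constant. By Lemma \ref{lem:mon} and analytic continuation,
\begin{equation}\label{eq:modW}
b\ \text{ is locally constant modulo }W_\R\text{ on }\mathfrak D^\circ.
\end{equation}
An arc in $\mathfrak D$ through a hyperelliptic Jacobian lifts to Teichm\"uller space after a double cover. So the conclusion of Lemma \ref{lem:conic} holds at every hyperelliptic Jacobian in $\mathfrak D$. If $L=\Sp_6$ then $W=0$, and this is already a contradiction.

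\subsection*{Real multiplication}
Here $H^1(X_s,\C)=V_1\oplus V_2\oplus V_3$, and $W_\C=V_1\otimes V_2\otimes V_3$. Let $w_1,w_2,w_3$ be linear coordinates on the Lie algebra of $X_s$ with $dw_i\in V_i$. The forms $dw_i$ are mutually orthogonal. In the coordinates $\ell_i=\ell(dw_i)$, the coefficient of $\ell_i\ell_j$ in $\varphi_\ell$, for $i\neq j$, is a sum of terms divisible by $dw_i\wedge d\bar w_i$ or by $dw_j\wedge d\bar w_j$. Such terms pair to zero with $W$. By Lemma \ref{lem:conic}, the conic $Q$ is therefore diagonal at every hyperelliptic Jacobian in $\mathfrak D$.

Choose a symplectic basis of $V$ whose normalized periods span an $F$-line. The domain $\mathfrak D$ is a product of three half-planes with coordinates $t_i$, and on it Riemann's theta function takes the form
$$
\theta(t,w)=\sum_{x\in\Z^3}\exp\Big(\pi i\,{}^tx\tau_0x+\pi i\sum_jt_jx_j^2+2\pi i\sum_jx_jw_j\Big).
$$
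Here $\tau_0$ is a constant real symmetric matrix, and $x_1,x_2,x_3$ are nonzero multiples of the three real embeddings of $x\in\Q^3\cong F$. Put
$$
\psi(t)=\frac{\partial^2\log\theta}{\partial w_1\partial w_2}(t,0)
=\frac{\partial_{w_1}\partial_{w_2}\theta(t,0)}{\theta(t,0)}.
$$
The number $x_1^2$ determines $x$ up to sign, and $x_1x_2\neq0$ for $x\ne0$. So there is no cancellation in the Fourier expansion of the numerator or of the denominator, and $\psi$ is a nonzero meromorphic function.

A congruence subgroup of $L$ acts by $w_j\mapsto w_j/(c_jt_j+d_j)$. It multiplies $\theta$ by $\exp(\pi i\sum c_jw_j^2/(c_jt_j+d_j))$ times a factor independent of $w$. Hence $\psi$ is modular of weight $(1,1,0)$.

We claim that $\psi$ is holomorphic. A non-simple threefold with multiplication by $F$ is isogenous to the cube of an elliptic curve, so such threefolds lie on countably many curves in $\mathfrak D$. A very general point of any component of the divisor $\theta(t,0)=0$ is therefore a Jacobian with a vanishing even theta constant, that is, a hyperelliptic Jacobian. There the Hessian of $\theta$ at $w=0$ is a nonzero multiple of $Q$, by the Riemann--Kempf singularity theorem. Since $Q$ is diagonal and nondegenerate, the numerator of $\psi$ vanishes along the component, and the heat equation shows that the denominator has a simple zero. This proves the claim.

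A holomorphic Hilbert modular form whose weight has both a zero entry and a nonzero entry vanishes \cite[Chapter I, \S4]{Fr}. Thus $\psi=0$, a contradiction.

\subsection*{Imaginary multiplication}
Here $H^1(X_s,\C)=P\oplus P^\vee$, where $P$ is the standard representation of $L_\C=\mathrm{GL}_3$. The constituents of $H_\C$ are $\det P$, $P$, $\mathrm{Sym}^2P^\vee\otimes\det P$ and their duals. So $W_\C=\det P\oplus\det P^\vee$. Because the signature is $(2,1)$, the variation $W$ becomes, on a finite cover, the first homology of a constant CM elliptic curve $A$.

A multiple of the $W$-component of $\nu$ is thus a morphism $f\colon S\to A$, which is torsion on a dense set of CM points. Apply \cite{Gao,Ts} to the section $(0,f)$ of $X\times A$. The closure of its image in the universal abelian variety is special, so up to a finite cover it is a torsion translate of an abelian subscheme. By (a) this subscheme has relative dimension zero, and $f$ is torsion. Together with \eqref{eq:modW}, this shows that $b$ is locally constant on $\mathfrak D^\circ$.

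The Baily--Borel compactification of a quotient of the $2$-ball adds only finitely many points. A general hyperplane section is therefore a complete curve in $\cA_3$ which meets the locus of non-hyperelliptic Jacobians. A finite cover of it carries a family of stable curves of compact type. Let $\lambda>0$ and $\delta_1$ be the degrees of the Hodge class and of the boundary on this family.

The biextension bundle of $\nu$ has degree $28\lambda-8\delta_1$ \cite[\S10]{Ha}. Its curvature is quadratic in $db$, so $28\lambda=8\delta_1$. On the other hand, the hyperelliptic divisor has degree $9\lambda-3\delta_1\geq0$ \cite[\S3H]{HM}, so $8\delta_1\le24\lambda$. This contradiction excludes the last case, and we have proved:

\begin{thm}\label{thm:quartic}
Up to isomorphism, only finitely many smooth complex plane quartics have a simple CM Jacobian and a Ceresa cycle whose Abel--Jacobi invariant is torsion.
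\end{thm}

\begin{rk}
This finite set is not empty, since it contains Beauville's curve $y^3=x^4+x$ \cite{Be}. Without the CM hypothesis the statement fails: Laga and Shnidman \cite{LS} found infinitely many one-parameter families of quartics with torsion Ceresa cycle. We do not know how to treat all non-simple CM Jacobians. For example, a normal function with values in $H^1(A_1)\otimes H^1(A_2)\otimes H^1(A_3)$ has only torsion shadows when the elliptic curves $A_i$ are pairwise non-isogenous.
\end{rk}

\end{document}
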